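\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bN}{\mathbb N}
\newcommand{\bH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\Ran}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
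\newcommand{\supp}{\operatorname{supp}}

\title{Boundary scaling limits and sharp half-space one-arm asymptotics\\ for critical percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical nearest-neighbour bond percolation on $\Z^d$, $d\ge11$, we find the scaling limit of clusters confined to a domain. The restricted two-point function converges to the Dirichlet Green function, and the restricted cluster converges to killed super-Brownian motion. In a half-space we obtain the asymptotics of the two-point function uniformly up to the boundary, and the scaling limit of the cluster of a boundary point. With a lower mass bound valid in every subgraph, this shows that the half-space one-arm probability and volume tail are asymptotic to constant multiples of $r^{-3}$ and $N^{-3/4}$, sharpening results of Chatterjee and Hanson. We also prove a strong law of large numbers, at Aizenman's scale $n^{d-6}$, for the number of spanning clusters of a cube.
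\end{abstract}

\tableofcontents

\section{Introduction}

Take critical Bernoulli bond percolation on $\Z^d$ in high dimensions, and let $\cC_\Lambda(x)$ be the cluster of $x$ when only the vertices of a set $\Lambda$ may be used. A boundary changes the critical exponents. For the half-space $\bH=\{x\in\Z^d:x_1\ge0\}$, Chatterjee and Hanson \cite{CH} showed that $\cC_\bH(0)$ reaches distance $r$ with probability of order $r^{-3}$, against $r^{-2}$ in the full lattice. This estimate, like the later ones for restricted clusters, holds up to constants. It leaves open whether the amplitude exists, and what a large cluster attached to the boundary looks like.

In the full lattice, Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK} answered the corresponding questions in two steps. They proved that the mass of the cluster converges to super-Brownian motion. They then showed that the cluster leaves macroscopic mass wherever it goes, so that arm events can be read off from the limiting measure. We carry out this scheme in the presence of a boundary. For an open set $D\subset\R^d$, put
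\[
D_n:=\Z^d\cap n\overline D,\qquad
\mu_n^{D,x}:=\frac1{\fa n^4}\sum_{w\in\cC_{D_n}(x)}\delta_{w/n},
\]
where $\fa$ is the constant in \eqref{eq:bulk} below. If $H=\{\xi\in\R^d:\xi_1>0\}$, then $H_n=\bH$.

The boundary problem is not a corollary of the full-lattice limit. That limit describes events of probability of order $n^{-2}$, and ours have probability of order $n^{-3}$. Moreover, a cluster started on the boundary feels it at every scale between $1$ and $n$, so an error $o(1)$ per scale could build up into a slowly varying correction. We deal with the first difficulty by an asymptotic Markov property at the pioneer points of a box, and with the second by a sum rule.

\subsection{Main results}

Throughout, the model is critical nearest-neighbour bond percolation on $\Z^d$ with $d\ge11$. We write $\tau_\Lambda(x,y)=\bP(y\in\cC_\Lambda(x))$. The Green function of Brownian motion is $G(\xi)=c_d|\xi|^{2-d}$, and $G_D$ is the Green function with killing outside $D$. A connected open set $D$ is \emph{admissible} if each boundary point is the vertex of a truncated open cone disjoint from $D$. Convex domains and Lipschitz domains are admissible.

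\begin{theorem}[Restricted two-point function]\label{thm:green}
If $D$ is admissible, then, locally uniformly in distinct $\xi,\zeta\in D$,
\[
n^{d-2}\,\tau_{D_n}(\fl{n\xi},\fl{n\zeta})\longrightarrow\fa\,G_D(\xi,\zeta).
\]
\end{theorem}

In the half-space we can go all the way to the boundary.

\begin{theorem}[Half-space two-point asymptotics]\label{thm:half}
There is a function $h:\{0,1,\dots\}\to(0,\infty)$ with $h(j)/j\to1$ such that, uniformly over $x,y\in\bH$ as $|x-y|\to\infty$,
\begin{equation}\label{eq:half}
\tau_\bH(x,y)\sim\fa c_d\Bigl[|x-y|^{2-d}-\bigl(|x-y|^2+4h(x_1)h(y_1)\bigr)^{1-d/2}\Bigr].
\end{equation}
\end{theorem}

This is the formula given by the method of images, with $h(j)$ as the effective height of layer $j$. We set
\[
\fb:=h(0).
\]
For example, $\tau_\bH(0,y)\sim2(d-2)c_d\,\fa\fb^2|y|^{-d}$ along the boundary. The same constant $\fb$ appears in all the boundary amplitudes below.

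\begin{theorem}[Lower mass bound in subgraphs]\label{thm:lmb}
There are $c,C>0$ such that for all $\Lambda\subset\Z^d$, $z\in\Z^d$, integers $r\ge1$, $x\in\Lambda\setminus Q_{z,4r}$ and $\eta>0$,
\begin{multline*}
\bP\bigl(\cC_\Lambda(x)\cap Q_{z,r}\ne\emptyset,\ |\cC_\Lambda(x)\cap Q_{z,4r}|\le\eta r^4\bigr)\\
\le Ce^{-c\eta^{-1/5}}\Bigl(\bP\bigl(\cC_\Lambda(x)\cap Q_{z,4r}\ne\emptyset\bigr)+r^{d-4}\max_{w\in Q_{z,4r}}\tau_\Lambda(x,w)\Bigr).
\end{multline*}
Here $Q_{z,r}=\{w\in\Z^d:\|w-z\|_\infty\le r\}$.
\end{theorem}

The next theorem involves the canonical measure $\bN^D_\xi$ of super-Brownian motion killed outside $D$, and its boundary version $\bN^\partial$; see Section~\ref{sec:sbm}. We write $|\mu|=\mu(\R^d)$ and $\Ran=\supp\mu$.

\begin{theorem}[Convergence of restricted clusters]\label{thm:cluster}
Let $\Psi(\mu,F)$ be a bounded function of a finite measure and a nonempty compact set, continuous for the weak and Hausdorff topologies, that vanishes on $\{|\mu|\le s\}$ for some $s>0$. For admissible $D$, $\xi\in D$ and $x=\fl{n\xi}$,
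\[
n^2\,\E\,\Psi\bigl(\mu_n^{D,x},n^{-1}\cC_{D_n}(x)\bigr)\longrightarrow\bN^D_\xi[\Psi(\mu,\Ran)].
\]
For the cluster of a boundary point of the half-space,
\[
n^3\,\E\,\Psi\bigl(\mu_n^{H,0},n^{-1}\cC_\bH(0)\bigr)\longrightarrow\fb\,\bN^\partial[\Psi(\mu,\Ran)].
\]
\end{theorem}

The last two results are consequences. In the first, $\gamma$ is the branching rate of Proposition~\ref{prop:ccfk}.

\begin{theorem}[Sharp half-space asymptotics]\label{thm:arm}
We have
\begin{align*}
\lim_{r\to\infty}r^3\,\bP\bigl(\cC_\bH(0)\not\subset\overline B(0,r)\bigr)&=\fb\,\bN^\partial\bigl(\Ran\not\subset\overline B(0,1)\bigr)\in(0,\infty),\\
\lim_{N\to\infty}N^{3/4}\,\bP\bigl(|\cC_\bH(0)|\ge N\bigr)&=\frac{\fb\,\fa^{3/4}}{\Gamma(1/4)}\sqrt{\frac83}\,\Bigl(\frac2\gamma\Bigr)^{1/4}.
\end{align*}
\end{theorem}

\begin{theorem}[Number of spanning clusters]\label{thm:span}
Let $\mathcal N_n$ be the number of clusters of the configuration restricted to $\{0,\dots,n\}^d$ that meet both $\{x_1=0\}$ and $\{x_1=n\}$. Then $n^{6-d}\mathcal N_n$ converges almost surely and in $L^2$ to a constant in $(0,\infty)$, given by \eqref{eq:spanconst}.
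\end{theorem}

\subsection{Discussion on the dimension and the inputs}

We use the following known results, all valid for $d\ge11$.

\begin{itemize}
\item \emph{Full-lattice estimates.} There is $\fa>0$ such that
\begin{equation}\label{eq:bulk}
\tau(x,y)\sim\fa\,G(x-y)\ \text{ as }|x-y|\to\infty,\qquad \bP(|\cC(0)|\ge N)\asymp N^{-1/2};
\end{equation}
see \cite{Har,FH,BA}. For $p\in[p_c/2,p_c]$ and $r\ge1$, by \cite{KN} and \cite[Theorem~1.2]{HMS},
\begin{equation}\label{eq:arm}
\bP_p(0\lr Q_r^c)\lesssim r^{-2}\exp\bigl(-c(p_c-p)^{1/2}r\bigr).
\end{equation}
\item \emph{Half-space estimates.} By \cite{CH},
\begin{equation}\label{eq:CH}
\bP(0\lr_\bH Q_r^c)\asymp r^{-3},\qquad\bP(|\cC_\bH(0)|\ge N)\asymp N^{-3/4}.
\end{equation}
By \cite{PS}, which completes \cite{CH,CHS}, for all $x,y\in\bH$,
\begin{equation}\label{eq:PS}
\tau_\bH(x,y)\asymp\frac{\bigl(1+\min\{x_1,|x-y|\}\bigr)\bigl(1+\min\{y_1,|x-y|\}\bigr)}{1+|x-y|^d}.
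\end{equation}
\end{itemize}

We also need two limit theorems. The first constructs the incipient infinite cluster (IIC) with an arbitrary distant target and an arbitrary distant obstacle. We state it in uniform rather than sequential form.

\begin{proposition}[Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS25}]\label{prop:iic}
There is a probability measure $\bP_\infty$ with the following property. For every cylinder event $E$ and $\eps>0$ there is $R$ such that
$|\bP(E\mid0\lr_\Lambda V)-\bP_\infty(E)|\le\eps$
whenever $\Lambda\supset Q_R$, $V\cap Q_R=\emptyset$ and $\bP(0\lr_\Lambda V)>0$.
\end{proposition}

\begin{proposition}[{\cite[Theorem~1.1]{CCFK}}]\label{prop:ccfk}
There is $\gamma>0$ such that, for every $s>0$, the restriction of $n^2\bP(\mu_n^{\R^d,0}\in\cdot)$ to $\{|\mu|>s\}$ converges weakly to the same restriction of the canonical law of the total occupation measure of $(\frac12\Delta,\gamma)$-super-Brownian motion.
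\end{proposition}

Beyond these inputs, our diagram estimates use $d>8$, and the almost sure convergence in Theorem~\ref{thm:span} uses $d>10$. We make no claim about spread-out models.

\subsection{Related work}

\emph{Restricted clusters.} The half-space exponents were found in \cite{CH}, and the two-point bounds were extended in \cite{CHS,PS}. Aizenman \cite{Aiz} identified $n^{d-6}$ as the scale of the number of spanning clusters, and tightness on that scale was proved in \cite{CHS} for clusters of the full lattice. To our knowledge, none of these estimates had been improved to an asymptotic equality.

\emph{Super-Brownian limits in the full lattice.} Proposition~\ref{prop:ccfk} rests on the convergence of $k$-point functions proved in \cite{CCHS26}. Independently, Blanc-Renaudie and Hutchcroft \cite{BRH} obtained convergence of the cluster as an embedded tree, under perturbative hypotheses. In their setting the interior half of Theorem~\ref{thm:cluster} could plausibly be extracted from that convergence, but the boundary statements lie below its resolution. We take from \cite{CCFK} the overall plan, the biasing and un-biasing of $\sigma$-finite laws, and the passage from mass to range. The last of these goes back to \cite{ALW}. Theorem~\ref{thm:lmb} extends \cite[Theorem~2.1]{CCFK} to subgraphs and improves its rate $\eta^{1/4}$. Its proof uses a change of measure along an exploration, in the tradition of \cite{AKN,DM}. Related bounds on the total volume appear in \cite{CHS} and in \cite[Lemma~6.9]{BRH}, the latter also by comparison with subcritical percolation.

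\emph{Pioneers and capacity.} Decomposing a cluster at its pioneers, and showing that it is sparse around most of them, is the method of Kozma and Nachmias \cite{KN}. For recent work on pioneers and on reversing the Simon--Lieb inequality, see \cite{AS,PS2}. The weights of Section~\ref{sec:exit} are modelled on the percolation capacity of Asselah, Schapira and Sousi \cite{ASS} and its expression through the IIC.

\subsection{Killed super-Brownian motion and its boundary measure}\label{sec:sbm}

For admissible $D$, let $\bN^D_\xi$ be the canonical law of the total occupation measure of the superprocess with branching rate $\gamma$ whose spatial motion is Brownian motion killed outside $D$. For $\phi\in C_c^+(\R^d)$, the function $u^D_\phi(\xi)=\bN^D_\xi[1-e^{-\mu(\phi)}]$ satisfies $u+\frac\gamma2G_D(u^2)=G_D\phi$; see \cite{Dyn,LG}. By the maximum principle it is the only continuous distributional solution of
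\begin{equation}\label{eq:pde}
\tfrac12\Delta u=\tfrac\gamma2u^2-\phi\quad\text{in }D,\qquad0\le u\le G_D\phi .
\end{equation}
The function $u^H_\phi$ has bounded Laplacian and vanishes on $\partial H$, so it is $C^1$ up to the boundary. We define $\bN^\partial$ as the measure on nonzero finite measures for which
\begin{equation}\label{eq:Ndef}
\bN^\partial[1-e^{-\mu(\phi)}]=\partial_1u^H_\phi(0),\qquad\phi\in C_c^+(\R^d).
\end{equation}
Informally, $\bN^\partial=\lim_{t\downarrow0}t^{-1}\bN^H_{te_1}$. Existence and uniqueness are checked in Section~\ref{sec:unbias}.

\subsection{The key formula}

Let $S$ be a box containing $x$. The BK inequality bounds $\tau_\Lambda(x,y)$ by a sum over the point where a connection first leaves $S$. We turn this bound into an asymptotic identity,
\[
\tau_\Lambda(x,y)\approx\sum_{a\in\partial S}\pi(a)\,\tau_\Lambda(a,y),
\]
in which the weights $\pi(a)\ge0$ depend on neither $\Lambda$ nor $y$. They can therefore be calibrated in the full lattice and then used in any domain. For a cube the identity is a mean value property. For a half-cube it carries information down to a boundary point. For a half-space it is the sum rule that produces $\fb$.

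Section~\ref{sec:lmb} proves Theorem~\ref{thm:lmb}, and Section~\ref{sec:exit} proves the identity. Section~\ref{sec:two} treats two-point functions, Section~\ref{sec:cluster} proves Theorem~\ref{thm:cluster}, and Section~\ref{sec:cons} derives Theorems~\ref{thm:arm} and~\ref{thm:span}.

\subsection{Notation}

We write $Q_r=Q_{0,r}$ and $\br x=1\vee|x|$, and $\overline B(\xi,r)$ is a closed Euclidean ball. The symbol $\lr_\Lambda$ denotes connection inside $\Lambda$, and $\tau_\Lambda(x,y,z)=\bP(y,z\in\cC_\Lambda(x))$. The subscript is dropped when $\Lambda=\Z^d$. Constants in $\lesssim$ and $\asymp$ depend only on $d$ and on objects declared fixed.

We use freely the BK inequality, the tree-graph inequality \cite{AN}, and the bound $\sum_v\br{x-v}^{s-d}\br v^{t-d}\lesssim\br x^{s+t-d}$ for $s,t>0$ with $s+t<d$. From \eqref{eq:PS} we get, for $x,y\in\bH$ and $j\ge0$,
\begin{gather}
\tau_\bH(x,y)\lesssim(1+x_1)\br{x-y}^{1-d},\qquad\sum_{w:\,w_1=j}\tau_\bH(x,w)\lesssim1+j,\label{eq:H1}\\
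\tau_\bH(0,y)\asymp(1+y_1)\br y^{-d},\qquad\tau_\bH(x,y)\asymp(1+x_1)\,\tau_\bH(0,y)\ \text{ if }|x|\le|y|/2.\label{eq:H2}
\end{gather}

\section{Lower mass bound in subgraphs}\label{sec:lmb}

We first count pioneers in the three geometries used in the paper. We then prove Theorem~\ref{thm:lmb} by lowering $p$ inside the box $Q_{z,4r}$. A cluster with little mass there does not detect the change, while crossing the box becomes very unlikely.

\subsection{Pioneers}

A \emph{cell of size $r$} is a set $S$, a root $o\in S$ and a set of \emph{exit edges} $e=(e^-,e^+)$ with $e^-\in S$, of one of the following types.
\begin{itemize}
\item \emph{Cube:} $S=Q_{o,r}$, and all edges leaving $S$ are exit edges.
\item \emph{Half-cube:} $S=Q_r\cap\bH$, $o=0$, and the exit edges go from $S$ to $\bH\setminus S$.
\item \emph{Half-space:} $S=\bH$, $o=re_1$, and all edges leaving $S$ are exit edges.
\end{itemize}
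Put $m=1/r$ for the half-cube and $m=1$ otherwise. Let $\partial S$ be the set of inner endpoints of exit edges, and $S_j$ the set of points of $S$ at $\ell_\infty$-distance $j$ from $\partial S$. Define
\[
A=\cC_S(o),\qquad\cP=A\cap\partial S,\qquad X=|\cP|.
\]
The points of $\cP$ are the \emph{pioneers}.

\begin{lemma}\label{lem:pioneer}
For every cell, $v\in S$ and $j\ge0$,
\begin{equation}\label{eq:layers}
\sum_{w\in S_j}\tau_S(v,w)\lesssim1+j,\qquad\sum_{w\in S_j}\tau_S(o,w)\lesssim m(1+j).
\end{equation}
For the cube and half-cube, $\E|A|\lesssim mr^2$, $\E|A|^2\lesssim mr^6$, and $\E X^k\lesssim mr^{2k-2}$ for $k=1,2,3$.
\end{lemma}

\begin{proof}
The set $\partial S$ lies in at most $2d$ coordinate hyperplanes, each bounding a half-space that contains $S$. So \eqref{eq:H1} gives the first bound in \eqref{eq:layers}, and the second when $m=1$.

Summing \eqref{eq:bulk} or \eqref{eq:H1} gives $\E|A|\lesssim mr^2$. Since $\sum_{a\in\partial S}\tau_S(v,a)\lesssim1$ and $\sum_w\tau_S(v,w)\lesssim r^2$, the tree-graph inequality gives $\E X^2\lesssim\E|A|$, $\E X^3\lesssim r^2\E|A|$ and $\E|A|^2\lesssim r^4\E|A|$. For the half-cube, \eqref{eq:CH} then gives
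\begin{equation}\label{eq:CS}
\E X\le\bigl(\E X^2\cdot\bP(X>0)\bigr)^{1/2}\lesssim(r\cdot r^{-3})^{1/2}=r^{-1}.
\end{equation}
It remains to prove the second bound in \eqref{eq:layers} for the half-cube. If $j\ge r/4$, the sum is $O(1)$ by \eqref{eq:H1}, which suffices. If $j<r/4$, cut the connection where it first reaches $\ell_\infty$-distance $\fl{r/2}$ from $0$. Then apply BK, \eqref{eq:CS} at that size, and the first bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lmb}}

Let $\cE$ be the event in the theorem and $U=Q_{z,4r}$. We may assume that $\eta$ is small and that $\eta r^4\ge1$. Then $\eps:=\eta^{-2/5}r^{-2}\le\eta^{1/10}$ is small. Let $\bP'$ have parameter $p_c-\eps$ on the edges inside $U$ and $p_c$ elsewhere.

\emph{Step 1: change of measure.} Explore $\cC_\Lambda(x)$ one edge at a time. The log-likelihood ratio of $\bP'$ to $\bP$ along the exploration stays at zero until the cluster reaches $U$. After that, each edge examined inside $U$ adds an independent increment of size $O(\eps)$ and $\bP$-mean $O(\eps^2)$. On $\cE$ at most $k=2d\eta r^4$ such edges are examined, and $k\eps^2=2d\eta^{1/5}$. By the maximal form of Hoeffding's inequality, the conditional probability that the sum drops below $-1$ within $k$ increments is at most $e^{-c\eta^{-1/5}}$. The exploration is finite and determines $\cE$, so
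\[
\bP(\cE)\le e^{-c\eta^{-1/5}}\,\bP(x\lr_\Lambda U)+e\,\bP'(x\lr_\Lambda Q_{z,r}).
\]

\emph{Step 2: crossing under $\bP'$.} Take a simple open path in $\Lambda$ from $x$, stopped on entering $Q_{z,r}$. Let $v$ be its last vertex with $\|v-z\|_\infty=4r$; from then on it stays in $U$. At the cost of a factor $2d$, suppose $v_1=z_1+4r$. Let $a$ be the first vertex after $v$ with $a_1=z_1+3r$. Walking backwards from $a$, let $w$ be the first vertex with $\|w-a\|_\infty=r$. It lies between $v$ and $a$, so $w\in U$.

The path contains three edge-disjoint connections: $x$ to $w$ in $\Lambda$, $w$ to $a$ in $a+(Q_r\cap\bH)$, and $a$ to $Q_{a,r}^c$ in $U$. There are $O(r^{d-1})$ choices of $a$. By BK, \eqref{eq:CS} and \eqref{eq:arm},
\[
\bP'(x\lr_\Lambda Q_{z,r})\lesssim r^{d-1}\cdot\max_{w\in U}\tau_\Lambda(x,w)\cdot r^{-1}\cdot r^{-2}e^{-c\sqrt\eps\,r}.
\]
Since $\sqrt\eps\,r=\eta^{-1/5}$, the theorem follows.\qed

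\begin{corollary}\label{cor:thin}
Let $\alpha=2$ with $x\in\Lambda$ arbitrary, or $\alpha=3$ with $(\Lambda,x)=(\bH,0)$. For $0<\delta<L$ there are $c,C>0$, depending only on $d,\delta,L$, such that for $n\ge C$ and $\eta>0$,
\[
\bP\bigl(\exists\,w\in\cC_\Lambda(x):\ \delta n\le|w-x|\le Ln,\ |\cC_\Lambda(x)\cap\overline B(w,\delta n)|\le\eta n^4\bigr)\le Cn^{-\alpha}e^{-c\eta^{-1/5}}.
\]
\end{corollary}

\begin{proof}
Let $r=\fl{\delta n/(10\sqrt d)}$. Each such $w$ lies in $Q_{z,r}$ for one of boundedly many $z\in r\Z^d$, and then $Q_{z,4r}\subset\overline B(w,\delta n/2)$. For these $z$, both terms in the bracket of Theorem~\ref{thm:lmb} are $O(n^{-\alpha})$, by \eqref{eq:bulk}--\eqref{eq:CH} and \eqref{eq:H1}.
\end{proof}

\section{The first-exit formula}\label{sec:exit}

Given $A$, a pioneer that tries to reach a distant target must avoid $A$ and competes with the other pioneers. We show that only the part of $A$ joined to it locally matters. Proposition~\ref{prop:iic} then evaluates the local effect, in the same way for every target. The section ends with a compactness lemma for functions that satisfy the resulting mean value property.

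\subsection{Regularity}

For $K\ge1$ and $a\in\partial S$, let $A_a=\cC_{S\cap Q_{a,K}}(a)$.

\begin{lemma}\label{lem:reg}
There is $c>0$ such that, for every cell,
\[
\E\sum_{a\in\cP}\ \sum_{w\in A\setminus A_a}\br{w-a}^{4-d}\lesssim mK^{-c}.
\]
\end{lemma}

\begin{proof}
If $a\in\cP$ and $w\in A\setminus A_a$, there are $v\in S$ and edge-disjoint open paths in $S$ from $v$ to $o$, $a$ and $w$. One of the last two leaves $Q_{a,K}$. Let $L=K^{1/(2d)}$.

Consider first the terms in which $v$ or $w$ lies outside $Q_{a,L}$. The sum of $\tau(v,w)\br{w-a}^{4-d}$ over the allowed $w$ is $O((L\vee|v-a|)^{6-d})$. If $v\in S_j$ then $|v-a|\ge j$. By BK and \eqref{eq:layers}, these terms contribute at most
\[
C\sum_{j\ge0}(L\vee j)^{6-d}\sum_{v\in S_j}\tau_S(o,v)\sum_{a\in\partial S}\tau_S(v,a)\lesssim m\sum_{j\ge0}(1+j)(L\vee j)^{6-d}\lesssim mL^{8-d}.
\]
In the other terms, $v$ is connected to distance $K-L$ disjointly from its connection to $o$. It lies within distance $L$ of $\partial S$, and given $v$ there are $O(L^{2d})$ choices of $(a,w)$. By \eqref{eq:arm} and \eqref{eq:layers}, the contribution is $O(mL^{2d+2}K^{-2})$.
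\end{proof}

\subsection{The weights}

A \emph{target} is a random finite set $\cT\subset\Z^d$ whose vertices are included independently of each other and of the percolation. A fixed point is an example. Given a cell, we take $\Lambda\supset Q_{o,2r}$ for the cube, $\Lambda=\bH$ for the half-cube, and $\Lambda=\Z^d$ for the half-space. Put $f(a)=\bP(a\lr_\Lambda\cT)$. For $0<q\le1/r$, call $(\Lambda,\cT)$ \emph{$q$-tame} if
\begin{equation}\label{eq:tame}
\bP(a\lr_\Lambda w,\ a\lr_\Lambda\cT)\le q\br{a-w}^{4-d}\qquad\text{for all }a,w\in S,
\end{equation}
and $\bP(w\in\cT)\le q/r$ for all $w$ within $\ell_\infty$-distance $r$ of $S$. In particular $f\le q$ on $S$.

Let $J$ be the number of clusters of $\Lambda\setminus A$ that meet $\cT$ and are joined to $A$ by an open exit edge. Considering the last vertex of $A$ on an open path, we see that
\begin{equation}\label{eq:J}
\{o\lr_\Lambda\cT\}=\{A\cap\cT\ne\emptyset\}\cup\{J\ge1\}.
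\end{equation}

\begin{proposition}[First-exit formula]\label{prop:exit}
For every $K$ there are random variables $F_a^K\in[0,2d]$, $a\in\partial S$, obtained from $A_a$ and the exit edges starting in $A_a$ by a translation-invariant rule that does not involve $\Lambda$ or $\cT$, such that for every cell and every $q$-tame pair,
\[
\E\Bigl|\,\E[J\mid A]-\sum_{a\in\cP}F^K_af(a)\Bigr|\le\eps(K,r)\,mq,\qquad\text{where }\lim_{K\to\infty}\limsup_{r\to\infty}\eps(K,r)=0.
\]
\end{proposition}

\begin{proof}
Fix a translation-invariant total order on oriented edges. For a finite deterministic $Z\subset S$ and an exit edge $e$ starting in $Z$, let
\[
\cE_e(Z)=\{e\text{ is open and }e^+\lr_{\Lambda\setminus Z}\cT\}.
\]
Let $\cI_e(Z)$ be the event that $\cE_e(Z)$ holds and no earlier open exit edge leads from $Z$ into $\cC_{\Lambda\setminus Z}(e^+)$. Put $p_e(Z)=\bP(\cI_e(Z))$. These events are independent of $\{A=Z\}$, and on $\{A=Z\}$ their indicators add up to $J$. Hence $\E[J\mid A]=\sum_{e:\,e^-\in\cP}p_e(A)$.

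\emph{Step 1: localization.} Let $a=e^-\in Z'\subset Z$. Each of $\cI_e(Z)$ and $\cI_e(Z')$ implies that $e$ is open and $a\lr_\Lambda\cT$. The two events agree unless $\cC_{\Lambda\setminus Z'}(e^+)$ meets $Z\setminus Z'$. By \eqref{eq:tame},
\[
|p_e(Z)-p_e(Z')|\le q\sum_{w\in Z\setminus Z'}\br{w-a}^{4-d}.
\]
By Lemma~\ref{lem:reg}, replacing every $p_e(A)$ by $p_e(A_{e^-})$ costs $O(mqK^{-c})$ in $L^1$.

\emph{Step 2: definition of the weights.} Let $Z\subset S\cap Q_{a,K}$ be connected and contain $a$, and let $\mathsf E$ be a set of exit edges starting in $Z$. Let $E_{Z,\mathsf E}$ be the event that all edges inside $Z$ are open and all edges leaving $Z$, except those of $\mathsf E$, are closed. On this event, if $\cT\cap Z=\emptyset$, then $a\lr_\Lambda\cT$ is equivalent to $\bigcup_{e\in\mathsf E}\cE_e(Z)$. This union is independent of $E_{Z,\mathsf E}$. Set
\[
c_a(Z,\mathsf E)=\bP_\infty(E_{Z-a,\mathsf E-a})/\bP(E_{Z,\mathsf E}).
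\]
There are finitely many shapes $(Z-a,\mathsf E-a)$. Condition on $\cT$ and apply Proposition~\ref{prop:iic}. This gives $R=R(K)>K$ such that, whenever $Q_{a,R}\subset\Lambda$,
\begin{equation}\label{eq:cap}
\Bigl|\bP\Bigl(\bigcup_{e\in\mathsf E}\cE_e(Z)\Bigr)-c_a(Z,\mathsf E)f(a)\Bigr|\le K^{-1}f(a)+C_K\,\bP(\cT\cap Q_{a,R}\ne\emptyset).
\end{equation}
Let $\mathsf E_{<e}$ be the set of exit edges from $Z$ that precede $e$, and $\mathsf E_{\le e}=\mathsf E_{<e}\cup\{e\}$. With $Z=A_a$, define
\[
F^K_a=\sum_{e:\,e^-=a}\bigl[c_a(Z,\mathsf E_{\le e})-c_a(Z,\mathsf E_{<e})\bigr].
\]
Let $\cI'_e(Z)=\cE_e(Z)\setminus\bigcup_{e'\in\mathsf E_{<e}}\cE_{e'}(Z)$. Each bracket above is the limit of $\bP(\cI_e'(Z))/f(a)$ for $\Lambda=\Z^d$ and a point target going to infinity. So it lies in $[0,1]$.

\emph{Step 3: summing the errors.} We have $\cI'_e(Z)\subset\cI_e(Z)$. On the difference, $\cE_e(Z)$ and some $\cE_{e'}(Z)$ are realized by different clusters. By BK, applied to the edge and target variables together, this has probability at most $C_Kq^2$. So, if $r\ge R$ and $Q_{a,R}\subset\Lambda$, then \eqref{eq:cap} and tameness give
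\[
\Bigl|\sum_{e:\,e^-=a}p_e(A_a)-F^K_af(a)\Bigr|\le(CK^{-1}+C_Kr^{-1})\,q .
\]
Sum over $a\in\cP$ and use $\E X\lesssim m$. The condition $Q_{a,R}\subset\Lambda$ fails only in the half-cube, for $a_1<R$. By \eqref{eq:H2}, the expected number of such pioneers is $O(R^2r^{-2})=o(m)$, and each contributes $O(q)$.
\end{proof}

Choose $K(r)\to\infty$ so slowly that $\eps(K(r),r)\to0$, and write $F_a=F_a^{K(r)}$. For a point target $y\notin S$, the variable $J$ is the indicator of $\{o\lr_\Lambda y\}$. Hence, uniformly over $q$-tame pairs as $r\to\infty$,
\begin{equation}\label{eq:exit}
\tau_\Lambda(o,y)=\sum_{a\in\partial S}\E[F_a;\,a\in A]\,\tau_\Lambda(a,y)+o(mq).
\end{equation}
Tameness of point targets is checked with
\begin{equation}\label{eq:three}
\tau(a,w,y)\le\sum_v\tau(a,v)\tau(w,v)\tau(v,y)\lesssim\ell^{2-d}\br{a-w}^{4-d},\qquad\ell=\br{y-a}\wedge\br{y-w},
\end{equation}
which follows by separating $|v-y|\ge\ell/2$ from $|v-y|<\ell/2$.

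\subsection{Harmonic measure and compactness}

For the cube rooted at $0$, let $\pi_r(a)=\E[F_a;\,a\in A]$. By \eqref{eq:H1}, $\pi_r(a)\lesssim r^{1-d}$. Let $\sigma$ and $t_0$ be the exit distribution and mean exit time of Brownian motion from $(-1,1)^d$, started at $0$. By Dynkin's formula, for $\psi\in C_c^\infty(\R^d)$, uniformly in $\xi$,
\begin{equation}\label{eq:dynkin}
\int\psi(\xi+\delta\zeta)\,\sigma(d\zeta)=\psi(\xi)+\tfrac12t_0\delta^2\Delta\psi(\xi)+o(\delta^2).
\end{equation}

\begin{lemma}\label{lem:sigma}
The measures $\sum_a\pi_r(a)\delta_{a/r}$ converge weakly to $\sigma$.
\end{lemma}

\begin{proof}
A subsequential limit $\sigma'$ has bounded density on the surface of the cube, so $G*\sigma'$ is continuous. Apply \eqref{eq:exit} with $\Lambda=\Z^d$ and $y=\fl{r\zeta}$, where $\|\zeta\|_\infty>2$. By \eqref{eq:bulk}, $G*\sigma'(\zeta)=G(\zeta)=G*\sigma(\zeta)$. The equality extends to the exterior of the cube by analyticity, to its surface by continuity, and to its interior by the maximum principle. Hence $\sigma'=\sigma$.
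\end{proof}

Weak convergence does not exclude oscillations of $\pi_r$ on small scales. The next lemma shows that they do no harm.

\begin{lemma}[Compactness]\label{lem:compact}
Let $U\subset\R^d$ be open and $f_n:\Z^d\to[0,\infty)$. Suppose that for every compact $V\subset U$ there is $C$ such that, uniformly over lattice points $x\in nV$:
\begin{enumerate}
\item[\rm(i)] $f_n(x)\le C$ for large $n$;
\item[\rm(ii)] $f_n(x')-f_n(x)\to0$ for neighbours $x'$ of $x$;
\item[\rm(iii)] for each small $\delta$, all large $n$ and all $r\in[\delta n,2\delta n]$, $|f_n(x)-\sum_a\pi_r(a)f_n(x+a)|\le C\delta$.
\end{enumerate}
Then every subsequence of $\xi\mapsto f_n(\fl{n\xi})$ has a further subsequence converging locally uniformly on $U$ to a continuous function. If the error in {\rm(iii)} tends to zero for each small $\delta$, the limit is harmonic.
\end{lemma}

\begin{proof}
Fix $\psi\in C_c^\infty(U)$ and put $g(x)=\psi(x/n)f_n(x)$. Let $W_\delta$ be the average of $\pi_r$ over $r\in[\delta n,2\delta n]$, normalized to have mass one. The normalizing factor tends to one by Lemma~\ref{lem:sigma}. For large $n$,
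\begin{equation}\label{eq:W}
W_\delta\lesssim(\delta n)^{-d},\qquad\sup_x\Bigl|g(x)-\sum_aW_\delta(a)g(x+a)\Bigr|\lesssim\delta.
\end{equation}
The function $\rho(a)=(n^{-d}\sum_x|g(x+a)-g(x)|^2)^{1/2}$ is symmetric and subadditive. By (ii) it tends to zero on unit vectors. Also
\[
\sum_aW_\delta(a)\rho(a)^2=2n^{-d}\sum_xg(x)\Bigl(g(x)-\sum_aW_\delta(a)g(x+a)\Bigr)\le C_1\delta.
\]
Let $\eps=\sqrt{2C_1\delta}$. The set $\mathcal Z=\{a\in Q_{2\delta n}:\rho(a)\le\eps\}$ has $W_\delta$-mass at least $1/2$, so $|\mathcal Z|\gtrsim(\delta n)^d$.

Suppose $\rho(z)\ge4M\eps$ for some $z\in Q_{\delta n}$ and integer $M$. For large $n$, a lattice path from $0$ to $z$ in $Q_{\delta n}$ contains points $z_0,\dots,z_M$ with $\rho(z_i)\in[4i\eps,(4i+1)\eps]$. The sets $z_i+\mathcal Z$ are disjoint subsets of $Q_{3\delta n}$, so $M\lesssim1$. Thus $\rho\lesssim\sqrt\delta$ on $Q_{\delta n}$.

Now use \eqref{eq:W} at a second scale $\delta_0$, with the Cauchy--Schwarz inequality. For $z\in Q_{\delta n}$ and large $n$,
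\[
\sup_x|g(x+z)-g(x)|\lesssim\delta_0+\delta_0^{-d/2}\rho(z)\lesssim\delta_0+\delta_0^{-d/2}\sqrt\delta.
\]
This is asymptotic equicontinuity, and the Arzel\`a--Ascoli argument applies. Under the last hypothesis, a limit satisfies $f(\xi)=\int f(\xi+\delta\zeta)\sigma(d\zeta)$ on each compact set for small $\delta$. Integrating against a test function and using \eqref{eq:dynkin} and the symmetry of $\sigma$ gives $\Delta f=0$.
\end{proof}

In our applications $f_n$ is a multiple of $\bP(\,\cdot\lr_\Lambda\cT)$, and (ii) follows from (i). Indeed, if $E$ is the event that the edge $xx'$ is open, then $\bP(E,x\lr_\Lambda\cT)=\bP(E,x'\lr_\Lambda\cT)$. Apply Proposition~\ref{prop:iic} at $x$ and at $x'$, conditionally on $\cT$. The two IIC probabilities are equal by symmetry and are at least $p_c$. The event that $\cT$ meets a fixed neighbourhood of $x$ will always be negligible after rescaling.

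\section{Convergence of the restricted two-point function}\label{sec:two}

The cube version of \eqref{eq:exit} makes every limit of a two-point function harmonic, which gives Theorem~\ref{thm:green}. The half-cube version compares a boundary point with a point at height $r$, and constructs the half-space IIC. The half-space version then shows that the comparison factor converges as $r\to\infty$.

\subsection{Proof of Theorem~\ref{thm:green}}

If $Q_{x,r}\subset\Lambda$ and $y\in Q_{x,r/2}$, then BK and Lemma~\ref{lem:pioneer} give
\begin{equation}\label{eq:near}
0\le\tau(x,y)-\tau_\Lambda(x,y)\le\sum_{a\in\partial Q_{x,r}}\tau_{Q_{x,r}}(x,a)\,\tau(a,y)\lesssim r^{2-d}.
\end{equation}
Let $D$ be any domain, let $y_n/n\to\zeta\in D$, and put $f_n=n^{d-2}\tau_{D_n}(\cdot,y_n)$. By \eqref{eq:exit} and \eqref{eq:three}, Lemma~\ref{lem:compact} applies on $D\setminus\{\zeta\}$, and any subsequential limit $g$ is harmonic there. We have $0\le g\le\fa G(\cdot-\zeta)$, and $\fa G(\cdot-\zeta)-g$ is bounded near $\zeta$ by \eqref{eq:near}. This difference therefore extends to a harmonic minorant of $\fa G(\cdot-\zeta)$ on $D$. The greatest such minorant is $\fa G(\cdot-\zeta)-\fa G_D(\cdot,\zeta)$, so $g\ge\fa G_D(\cdot,\zeta)$.

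For the reverse inequality, suppose first that $D$ is the interior of a union of closed cubes of a dyadic grid. Apart from a polar set of codimension two, each boundary point has a neighbourhood in which $D$ is a coordinate half-space. Let $x/n$ be near such a point, with $x$ at depth $j$, and let $r=\fl{cn}$ with $c$ small. Let $X'$ count the points of $\partial Q_{x,r}$ joined to $x$ in $D_n\cap Q_{x,r}$. As in Lemma~\ref{lem:pioneer}, \eqref{eq:H1} gives $\E X'^2\lesssim(1+j)r$. Since $\bP(X'>0)\lesssim r^{-2}$, BK and Cauchy--Schwarz give
\[
f_n(x)\lesssim\E X'\lesssim\bigl((1+j)/r\bigr)^{1/2}.
\]
So $g$ tends to zero at these boundary points. The bounded harmonic function $g-\fa G_D(\cdot,\zeta)$ vanishes at infinity and on the boundary outside a polar set. It is therefore zero.

For admissible $D$, let $D^{(k)}$ be the interior of the union of the closed dyadic cubes of side $2^{-k}$ that meet $\overline D$. By monotonicity in the domain, $g\le\fa G_{D^{(k)}}(\cdot,\zeta)$. The Brownian exit times from $D^{(k)}$ decrease to the exit time from $\overline D$, which equals that from $D$ almost surely by the cone condition. Hence $G_{D^{(k)}}\downarrow G_D$, and $g=\fa G_D(\cdot,\zeta)$. As $(y_n)$ was arbitrary, the convergence is locally uniform in both variables.\qed

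\subsection{The half-space incipient infinite cluster}

In this subsection $y\in\bH$, and $o(1)$ refers to the limit in which $r\to\infty$ and $|y|/r\to\infty$.

\begin{lemma}\label{lem:linear}
Uniformly in $a\in Q_r\cap\bH$, we have $\tau_\bH(a,y)/\tau_\bH(re_1,y)=a_1/r+o(1)$.
\end{lemma}

\begin{proof}
We first check tameness. For fixed $L$, all $a,w\in Q_{Lr}\cap\bH$ and $|y|/r$ large, we claim that
\begin{equation}\label{eq:threeH}
\tau_\bH(a,w,y)\le\sum_{v\in\bH}\tau_\bH(a,v)\tau(w,v)\tau_\bH(v,y)\lesssim r\,\tau_\bH(0,y)\br{a-w}^{4-d}.
\end{equation}
For $|v|\le|y|/2$, use $\tau_\bH(v,y)\lesssim\br v\tau_\bH(0,y)$ and $\sum_v\br v\tau(a,v)\tau(w,v)\lesssim r\br{a-w}^{4-d}$. By \eqref{eq:H1}, the other $v$ contribute at most
\[
C\sum_{|v|>|y|/2}r|v|^{3-2d}(1+y_1)\br{v-y}^{1-d}\lesssim r(1+y_1)|y|^{4-2d}\lesssim r\,\tau_\bH(0,y)|y|^{4-d}.
\]
This proves \eqref{eq:threeH}. By \eqref{eq:H2}, $r\tau_\bH(0,y)\asymp\tau_\bH(re_1,y)$. So Lemma~\ref{lem:compact} applies on $H$, at scale $r$, to $\tau_\bH(\cdot,y)/\tau_\bH(re_1,y)$. Every limit $f$ is harmonic, with $0\le f(\xi)\le C\xi_1$ and $f(e_1)=1$. Odd reflection and Liouville's theorem give $f(\xi)=\xi_1$. The convergence is uniform up to the boundary because the ratio is $O((1+a_1)/r)$.
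\end{proof}

For the half-cube and a cylinder event $E$ of the edges of $\bH$, define
\[
\beta_r(E)=\sum_{a\in\partial S}a_1\,\E[F_a;\,E,\,a\in A].
\]
We write $\beta_r$ when $E$ is the sure event.

\begin{proposition}\label{prop:hiic}
For every such $E$,
\begin{equation}\label{eq:beta}
\bP(E,\,0\lr_\bH y)=\bigl(\beta_r(E)+o(1)\bigr)\,\frac{\tau_\bH(re_1,y)}r.
\end{equation}
Moreover, $\bP^+_\infty(E):=\lim_{|y|\to\infty}\bP(E\mid0\lr_\bH y)$ exists. For each $j\ge0$, the ratio $\tau_\bH(je_1,y)/\tau_\bH(0,y)$ has a limit in $(0,\infty)$ as $|y|\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{eq:threeH}, $(\bH,\{y\})$ is $q$-tame for the half-cube, with $mq\asymp\tau_\bH(re_1,y)/r$. Suppose $E$ depends on the edges of $Q_L$, and take $r>2L$. Let $J^\circ\le J$ indicate that some exit edge $e$ from $A$ is open and $e^+\lr y$ in $\bH\setminus(A\cup Q_L)$. Given $A$, the variable $J^\circ$ is independent of $E$. By \eqref{eq:tame} with $w\in Q_L$, we have $\E[J-J^\circ]\lesssim L^dr^{4-d}q\,\E X=o(mq)$. Hence
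\[
\bP(E,\,0\lr_\bH y)=\E\bigl[\mathbf 1_E\,\E[J\mid A]\bigr]+o(mq)=\sum_a\E[F_a;\,E,\,a\in A]\,\tau_\bH(a,y)+o(mq).
\]
Lemma~\ref{lem:linear} and $\E X\lesssim1/r$ now give \eqref{eq:beta}.

By \eqref{eq:beta} and \eqref{eq:H2}, $\beta_r\asymp1$ for large $r$. Therefore $\bP(E\mid0\lr_\bH y)=\beta_r(E)/\beta_r+o(1)$. The main term does not depend on $y$, so the left side satisfies the Cauchy criterion as $|y|\to\infty$.

Finally, the root enters Lemma~\ref{lem:reg} and Proposition~\ref{prop:exit} only through upper bounds on $\tau_S(o,\cdot)$. By Harris' inequality, $\tau_S(je_1,\cdot)\le p_c^{-j}\tau_S(0,\cdot)$ for $r\ge j$. So \eqref{eq:beta} also holds with root $je_1$, with a different coefficient independent of $y$. The same Cauchy argument gives the last limit, which is positive and finite by \eqref{eq:H2}.
\end{proof}

\subsection{The sum rule}

\begin{proposition}\label{prop:sum}
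The limit $\fb:=\lim_{r\to\infty}\beta_r$ exists in $(0,\infty)$. The expected number of pioneers $s_n:=\sum_{a:\,a_1=0}\tau_\bH(ne_1,a)$ converges to $2\fa\fb$.
\end{proposition}

\begin{proof}
\emph{Step 1: $s_n$ converges.} By \eqref{eq:H2}, $s_n\asymp1$. Fix $K$ and apply Proposition~\ref{prop:exit} to the half-space cell of size $n$, with target $y=-Ne_1$. By \eqref{eq:three} we may take $q=CN^{2-d}$ for large $N$. Divide by $\tau(0,y)$ and let $N\to\infty$. By \eqref{eq:bulk} and dominated convergence,
\[
\Bigl|1-\sum_{a:\,a_1=0}\E[F^K_a;\,a\lr_\bH ne_1]\Bigr|\lesssim\eps(K,n).
\]
Here $F^K_a$ is the translate of a fixed cylinder function $F^K_0$, and $|ne_1-a|\ge n$. By Proposition~\ref{prop:hiic}, the sum is $(\E^+_\infty[F^K_0]+o(1))s_n$ as $n\to\infty$. Thus
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\bigl|1-\E^+_\infty[F^K_0]\,s_n\bigr|=0,
\]
which forces $\limsup s_n=\liminf s_n$.

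\emph{Step 2: $\beta_r$ converges.} Let $P(\zeta)=(d-2)c_d\,\zeta_1|\zeta|^{-d}$ be the Poisson kernel of $H$. Its integral over $\{\zeta_1=1\}$ is one, and $G_H(\delta e_1,\zeta)/\delta\to2P(\zeta)$ locally uniformly in $\zeta\in H$ as $\delta\to0$. By translation invariance, $s_n=\sum_{y:\,y_1=n}\tau_\bH(0,y)$. The terms with $|y|>Ln$ contribute $O(1/L)$. To the others apply \eqref{eq:beta} with $r=\fl{\delta n}$, and then Theorem~\ref{thm:green}. This yields
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\bigl|s_n-2\fa\beta_{\fl{\delta n}}\bigr|=0.
\]
For each $\delta<1$, the sequence $\fl{\delta n}$ takes every large integer value. Hence $\beta_r\to\lim_ns_n/(2\fa)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:half}}

Define $h(j)=\fb\lim_{|y|\to\infty}\tau_\bH(je_1,y)/\tau_\bH(0,y)$, so that $h(0)=\fb$. By \eqref{eq:beta} and Proposition~\ref{prop:sum}, the ratio in this definition is asymptotic to $j/\fb$ when $j\to\infty$ and $|y|/j\to\infty$. So $h(j)/j\to1$. Treating bounded and unbounded $j$ separately, we get
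\begin{equation}\label{eq:lift}
\frac{\tau_\bH(je_1,y)}{h(j)}\sim\frac{\tau_\bH(0,y)}{h(0)}\qquad\text{as }\frac{|y|}{1+j}\to\infty.
\end{equation}
Let $n=\fl{|x-y|}$. It suffices to prove \eqref{eq:half} along sequences for which $x_1/n$ and $y_1/n$ converge in $[0,\infty]$. If one limit is infinite then both are, and \eqref{eq:near} applies. If both are positive and finite, use Theorem~\ref{thm:green}, horizontal translation invariance, and the reflection formula for $G_H$.

Otherwise, move each point whose limit is zero vertically to height $\fl{\delta n}$. Divide both sides of \eqref{eq:half} by $h(x_1)h(y_1)$. The move changes each side by a factor that tends to one as $n\to\infty$ and then $\delta\to0$. For the left side this is \eqref{eq:lift}. The right side is $(1+O(\delta))\,2(d-2)c_d\,\fa\,n^{-d}$ both before and after the move. The moved points fall under the previous case.\qed

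\section{Convergence of the restricted cluster}\label{sec:cluster}

The Laplace functional of the cluster measure is the probability of reaching a sparse random target. Expanding the first-exit formula to second order shows that its limit solves an equation of the form \eqref{eq:pde}. The coefficient of $u^2$ does not depend on the domain, so Proposition~\ref{prop:ccfk} identifies it. We then pass to a boundary point, and finally from Laplace functionals to laws and ranges.

Fix an admissible $D$ and a nonzero $\phi\in C_c^+(\R^d)$. Let $\cT$ contain each $w$ with probability $1-\exp(-\phi(w/n)/(\fa n^4))$, and put
\[
u_n(x)=n^2\,\bP(x\lr_{D_n}\cT)=n^2\,\E\bigl[1-e^{-\mu_n^{D,x}(\phi)}\bigr].
\]
A first moment bound gives
\begin{equation}\label{eq:first}
u_n(x)\le\frac1{\fa n^2}\sum_w\tau_{D_n}(x,w)\phi(w/n)\lesssim1.
\end{equation}
The same bound in $\Z^d$, with BK, gives
\begin{equation}\label{eq:ghost}
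\bP(a\lr w,\ a\lr\cT)\lesssim n^{-2}\br{a-w}^{4-d}\qquad\text{for all }a,w\in\Z^d.
\end{equation}
So for large $n$ the target is $q$-tame with $q=Cn^{-2}$ in all the cells used below.

\subsection{The equation in the interior}

\begin{proposition}\label{prop:interior}
We have $u_n(\fl{n\xi})\to u^D_\phi(\xi)$, locally uniformly in $\xi\in D$.
\end{proposition}

\begin{proof}
\emph{Step 1: second-order expansion.} Let $x/n$ lie in a compact subset of $D$, let $\delta$ be small, and take the cube with root $x$ and size $r\in[\delta n,2\delta n]$. Put $\Phi=(\fa n^4)^{-1}\sum_{w\in A}\phi(w/n)$. By \eqref{eq:J},
\begin{equation}\label{eq:cond}
\bP(x\lr_{D_n}\cT\mid A)=1-e^{-\Phi}\,\bP(J=0\mid A).
\end{equation}
By BK, the $k$th factorial moment of $J$ given $A$ is at most $(2dqX)^k$. By the Bonferroni inequalities, \eqref{eq:cond} equals
\[
\Phi+\E[J\mid A]-\tfrac12\E[J(J-1)\mid A]+O(\Phi^2+qX\Phi+q^3X^3).
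\]
By Lemma~\ref{lem:pioneer} and Cauchy--Schwarz, the error has expectation $O(\delta^4n^{-2})$.

\emph{Step 2: the second factorial moment.} Condition on $A=Z$, and let $e\ne e'$ be exit edges from $Z$. Expand $\bP(\cI_e(Z)\cap\cI_{e'}(Z))$ and $p_e(Z)p_{e'}(Z)$ over the values $Y,Y'$ of the clusters of $e^+$ and $e'^+$ in $D_n\setminus Z$. If $Y$ and $Y'$ are disjoint and not adjacent, the corresponding events involve disjoint sets of variables, so the two terms agree. In each expansion, the remaining terms sum to at most
\[
\sum_{|w-w'|\le1}\bP(e^+\lr w,\ e^+\lr\cT)\,\bP(e'^+\lr w',\ e'^+\lr\cT)\lesssim n^{-4}\br{e^--e'^-}^{8-d}.
\]
For the first expansion this uses BK, since the two clusters are distinct on $\cI_e(Z)\cap\cI_{e'}(Z)$. The last bound is \eqref{eq:ghost}. The diagonal terms $p_e(Z)^2$ obey the same bound. For every $L$,
\[
\E\sum_{a,a'\in\cP}\br{a-a'}^{8-d}\lesssim L^d\,\E X+L^{8-d}\,\E X^2,
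\]
so this expectation is $o(n^2)$. Hence $\E[J(J-1)]=\E\bigl[\E[J\mid A]^2\bigr]+o(n^{-2})$.

Let $\Sigma=n^{-2}\sum_{a\in\cP}F_au_n(a)$ and $\Xi=|\E[J\mid A]-\Sigma|$. Both $\E[J\mid A]$ and $\Sigma$ are $O(qX)$, and $\E\,\Xi=o(q)$ by Proposition~\ref{prop:exit}. Therefore
\[
\E\bigl|\E[J\mid A]^2-\Sigma^2\bigr|\lesssim(\E\,\Xi)^{1/2}(q^3\E X^3)^{1/2}=o(n^{-2}).
\]
Altogether, uniformly in $x$ and $r$ as above,
\begin{equation}\label{eq:expansion}
u_n(x)=\sum_a\pi_r(a)u_n(x+a)+n^2\E\Phi-\tfrac12n^2\E\Sigma^2+O(\delta^4)+o(1).
\end{equation}

\emph{Step 3: passage to the limit.} The terms $n^2\E\Phi$ and $n^2\E\Sigma^2$ are $O(\delta^2)$, so Lemma~\ref{lem:compact} applies. The numbers $\kappa_r=r^{-2}\E[(\sum_{a\in\cP}F_a)^2]$ are bounded and do not depend on $x$, $D$ or $\phi$. From any subsequence, extract one along which:
\begin{itemize}
\item $u_n(\fl{n\,\cdot})$ converges locally uniformly to a continuous $u$ on $D$;
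\item the same functions for the domain $\R^d$ converge in this way to some $\tilde u$;
\item $\kappa_{\lceil\delta n\rceil}$ converges to some $\kappa(\delta)$ for every rational $\delta>0$.
\end{itemize}
By Theorem~\ref{thm:green} for a cube and dominated convergence, the limit of $n^2\E\Phi$ at $x=\fl{n\xi}$, $r=\lceil\delta n\rceil$ is $t_0\delta^2\phi(\xi)+o(\delta^2)$. So \eqref{eq:expansion} gives, locally uniformly in $\xi$ as $\delta\to0$ through the rationals,
\[
u(\xi)=\int u(\xi+\delta\zeta)\,\sigma(d\zeta)+t_0\delta^2\phi(\xi)-\tfrac12\delta^2\kappa(\delta)u(\xi)^2+o(\delta^2).
\]
Choose rationals $\delta_j\to0$ with $\kappa(\delta_j)/t_0\to\gamma'$. Integrating against test functions and using \eqref{eq:dynkin}, we get $\frac12\Delta u=\frac{\gamma'}2u^2-\phi$ in $D$. The function $\tilde u$ solves this equation in $\R^d$ with the same $\gamma'$.

\emph{Step 4: identification.} By \eqref{eq:bulk}, clusters with $|\mu|\le s$ contribute $O(s^{1/2})$ to $\tilde u$. Proposition~\ref{prop:ccfk} and translation invariance therefore give $\tilde u=u^{\R^d}_\phi$. This function is nonzero and solves \eqref{eq:pde}, so $\gamma'=\gamma$. Finally, $u\le G_D\phi$ by \eqref{eq:first} and Theorem~\ref{thm:green}. Uniqueness in \eqref{eq:pde} gives $u=u^D_\phi$.
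\end{proof}

\subsection{Starting on the boundary}

\begin{proposition}\label{prop:boundary}
For $D=H$, we have $n\,u_n(0)\to\fb\,\partial_1u^H_\phi(0)$.
\end{proposition}

\begin{proof}
Use \eqref{eq:cond} in the half-cube of size $r=\lceil\delta n\rceil$. By Lemma~\ref{lem:pioneer},
\[
\bP(0\lr_\bH\cT)=\E J+O(\E\Phi+q^2\E X^2)=\E J+O(\delta n^{-3}).
\]
For fixed $\delta$ we have $mq=O(n^{-3})$, so Proposition~\ref{prop:exit} gives
\[
n\,u_n(0)=n\sum_{a\in\partial S}\E[F_a;\,a\in A]\,u_n(a)+O(\delta)+o(1).
\]
The coefficients $n\E[F_a;\,a\in A]$ sum to $O(1/\delta)$. By \eqref{eq:first} and \eqref{eq:H1}, $u_n(a)\lesssim(1+a_1)/n$. Together with Proposition~\ref{prop:interior}, this shows that $u_n(a)-u^H_\phi(a/n)\to0$ uniformly on $\partial S$. Also $u^H_\phi(\xi)=\xi_1\partial_1u^H_\phi(0)+o(|\xi|)$ as $\xi\to0$. Hence $n\,u_n(0)-\beta_r\,\partial_1u^H_\phi(0)$ tends to zero as $n\to\infty$ and then $\delta\to0$. Proposition~\ref{prop:sum} concludes the proof.
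\end{proof}

\subsection{Proof of Theorem~\ref{thm:cluster}}\label{sec:unbias}

Let $\alpha=2$ in the interior case. Let $\alpha=3$ and $\xi=0$ in the boundary case. Let $\nu_n$ be $n^\alpha$ times the law of the pair $(\mu,F)$ formed by the rescaled measure and cluster. By \eqref{eq:bulk}--\eqref{eq:CH}, for all $s>0$,
\begin{equation}\label{eq:tails}
\nu_n(|\mu|>s)\lesssim s^{-\alpha/4},\qquad\nu_n(\operatorname{diam}F>s)\lesssim s^{-\alpha}.
\end{equation}

\emph{Biasing.} By \eqref{eq:tails}, the measures $\hat\nu_n=(1-e^{-|\mu|})\nu_n$ have bounded mass, are tight, and satisfy $\hat\nu_n(|\mu|\le s)\lesssim s^{1-\alpha/4}$. Let $\hat\nu$ be a subsequential limit. It does not charge $\{\mu=0\}$, so we may define $\nu=(1-e^{-|\mu|})^{-1}\hat\nu$.

\emph{The measure.} The function $(1-e^{-\mu(\phi)})/(1-e^{-|\mu|})$ is bounded, and continuous away from $\mu=0$. By Propositions~\ref{prop:interior} and~\ref{prop:boundary}, $\mathcal L(\phi):=\nu[1-e^{-\mu(\phi)}]$ equals $u^D_\phi(\xi)$, respectively $\fb\,\partial_1u^H_\phi(0)$, for $\phi\in C_c^+(\R^d)$. Monotone convergence determines $\mathcal L(\phi+1)$, which is finite. Since
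\[
\hat\nu[e^{-\mu(\phi)}]=\mathcal L(\phi+1)-\mathcal L(\phi),
\]
the law of $\mu$ under $\nu$ is determined. It is $\bN^D_\xi$, respectively $\fb\bN^\partial$. This argument also shows that \eqref{eq:Ndef} defines exactly one measure.

\emph{The range.} Under $\hat\nu$, the set $F$ is connected and contains $\xi$ and $\supp\mu$. For $\delta,\eta>0$, the set of pairs such that
\[
\mu(\overline B(\zeta,\delta))\ge\eta\quad\text{for all }\zeta\in F\text{ with }|\zeta-\xi|>2\delta
\]
is closed. By Corollary~\ref{cor:thin} and \eqref{eq:tails}, the $\hat\nu_n$-mass of its complement tends to zero as $n\to\infty$ and then $\eta\to0$. The portmanteau theorem, applied for each rational $\delta$, gives $F\setminus\{\xi\}\subset\supp\mu$ almost everywhere. Since $F$ is connected and $\mu\ne0$, it follows that $F=\supp\mu$.

So $\hat\nu_n$ converges, and we obtain the theorem by testing against $\Psi/(1-e^{-|\mu|})$. The same proof covers functions $\Psi$ that are only continuous almost everywhere for the limit.\qed

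\section{Consequences: sharp half-space asymptotics and spanning clusters}\label{sec:cons}

Both proofs follow one pattern. The lower mass bound removes clusters of small mass, Theorem~\ref{thm:cluster} handles the others, and a symmetry of the limit shows that the relevant event has a null boundary.

\subsection{Proof of Theorem~\ref{thm:arm}}

If $u$ solves \eqref{eq:pde} in $H$ with source $\phi$, then $t^2u(t\,\cdot)$ solves it with source $t^4\phi(t\,\cdot)$. By \eqref{eq:Ndef}, dilating space by $t$ and multiplying mass by $t^4$ therefore maps $\bN^\partial$ to $t^3\bN^\partial$. Hence
\[
\bN^\partial(\Ran\not\subset\overline B(0,t))=\theta t^{-3},\qquad\bN^\partial(|\mu|>s)=\theta's^{-3/4}
\]
for some $\theta,\theta'$, which are finite by \eqref{eq:tails} and the portmanteau theorem. In particular, neither the radius nor the mass has an atom at a positive value. By Theorem~\ref{thm:cluster}, for every $s>0$,
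\[
n^3\,\bP\bigl(\cC_\bH(0)\not\subset\overline B(0,n),\ |\mu_n^{H,0}|>s\bigr)\longrightarrow\fb\,\bN^\partial\bigl(\Ran\not\subset\overline B(0,1),\ |\mu|>s\bigr).
\]
By Corollary~\ref{cor:thin}, the same quantity with $|\mu_n^{H,0}|\le s$ is at most $Ce^{-cs^{-1/5}}$. Letting $s\to0$ gives the first limit along integers, and monotonicity extends it to real $r$. The limit is positive by \eqref{eq:CH}.

In the same way $n^3\bP(|\cC_\bH(0)|>\fa n^4)\to\fb\theta'$, so the second limit is $\fb\fa^{3/4}\theta'$. To compute $\theta'$, take $\phi_k\uparrow1$ in $C_c^+(\R^d)$. The functions $u^H_{\phi_k}$ are at most $\sqrt{2/\gamma}$ by the maximum principle. They increase to $\bN^H_\xi[1-e^{-|\mu|}]$, which is a function $v(\xi_1)$ of the height alone. Their Laplacians are uniformly bounded, so they converge locally in $C^1(\overline H)$. Thus
\[
\Gamma(1/4)\,\theta'=\bN^\partial[1-e^{-|\mu|}]=v'(0),\qquad v''=\gamma v^2-2,\qquad v(0)=0.
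\]
The function $v$ is bounded and concave, so it tends to $\sqrt{2/\gamma}$ and $v'$ tends to zero. Multiplying the equation by $v'$ and integrating gives $v'(0)^2=\frac83\sqrt{2/\gamma}$.\qed

\subsection{Proof of Theorem~\ref{thm:span}}

Let $\Lambda=\{0,\dots,n\}^d$ and $M_x=|\cC_\Lambda(x)|/(\fa n^4)$. Counting each cluster through its vertices gives
\begin{equation}\label{eq:count}
n^{6-d}\,\E\mathcal N_n=\frac1{\fa n^d}\sum_{x\in\Lambda}n^2\,\E\bigl[M_x^{-1};\ \cC_\Lambda(x)\text{ spans}\bigr].
\end{equation}

\emph{Step 1: truncation.} A spanning cluster through $x$ leaves $Q_{x,n/3}$. By Corollary~\ref{cor:thin} and a dyadic decomposition of the mass, $n^2\E[M_x^{-1};\,\cC_\Lambda(x)\text{ spans},\,M_x\le s]$ tends to zero with $s$, uniformly in $x$ and large $n$. We may therefore replace $M_x^{-1}$ by $\psi_s(M_x)$, where $\psi_s$ is continuous, $0\le\psi_s(t)\le1/t$, $\psi_s(t)=1/t$ for $t\ge s$, and $\psi_s(t)=0$ for $t\le s/2$. The summands in \eqref{eq:count} are then uniformly bounded.

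\emph{Step 2: inclusion--exclusion.} Let $I$ range over $(0,1)$, $(-\infty,1)$, $(0,\infty)$ and $\R$. Put $D^I=I\times(0,1)^{d-1}$, and let $k(I)$ be the number of infinite ends of $I$. The cluster $\cC_\Lambda(x)$ avoids $\{x_1=0\}$ exactly when the cluster of $x$ in $D_n^{(-\infty,1)}$ lies in $\{x_1>0\}$, and then the two coincide. The analogous statements hold for the other face and for both faces. So each summand is an alternating sum of four expectations, each involving a single restricted cluster.

To apply Theorem~\ref{thm:cluster}, let $\ell$ be the minimum of the first coordinate on $\Ran$, and let $I$ be unbounded to the left. We need $\bN_\xi^{D^I}(\ell=0)=0$ for almost every $\xi\in(0,1)^d$. Put $\chi(\xi)=\bN^{D^I}_\xi(\ell<0)$, which is $O(\xi_1^{-2})$ by \eqref{eq:tails}. For small $t>0$ we have $D^I-te_1\subset D^I$, so monotonicity in the domain gives
\[
\chi(\xi-te_1)\ge\bN^{D^I}_\xi(\ell<t)\ge\chi(\xi)+\bN^{D^I}_\xi(\ell=0).
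\]
Integrate over a compact subset of $(0,1)^d$ and let $t\to0$. This proves the claim, and the other face is symmetric. By dominated convergence and Step~1, $n^{6-d}\E\mathcal N_n$ converges to the finite number
\begin{equation}\label{eq:spanconst}
\frac1\fa\lim_{s\downarrow0}\int_{(0,1)^d}\sum_I(-1)^{k(I)}\,\bN^{D^I}_\xi\bigl[\psi_s(|\mu|);\ \Ran\subset[0,1]^d\bigr]\,d\xi.
\end{equation}

\emph{Step 3: positivity.} Let $D=D^\R$ be the infinite tube. Each cluster of $D_n$ that meets both $\{x_1<0\}$ and $\{x_1>n\}$ contains a spanning cluster of $\Lambda$. Take nonzero $\phi_1,\phi_2\in C_c^+(D)$ supported in $\{\xi_1<0\}$ and $\{\xi_1>1\}$ respectively. Counting as in \eqref{eq:count}, and using Theorem~\ref{thm:cluster} with Fatou's lemma, we see that \eqref{eq:spanconst} is at least
\[
\frac1\fa\int_{(0,1)^d}\bN^D_\xi\bigl[|\mu|^{-1};\ \mu(\phi_1)\mu(\phi_2)>0\bigr]\,d\xi.
\]
This is positive, because $\bN^D_\xi[\mu(\phi_1)\mu(\phi_2)]=\gamma\,G_D(G_D\phi_1\cdot G_D\phi_2)(\xi)>0$.

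\emph{Step 4: concentration.} Flipping an edge changes $\mathcal N_n$ by at most one. A change can occur only if, with the edge closed, its endpoints lie in different clusters, one meeting $\{x_1=0\}$ and the other meeting $\{x_1=n\}$. By the Efron--Stein inequality, BK and \eqref{eq:arm},
\[
\operatorname{Var}\mathcal N_n\lesssim n^{d-1}\sum_{j=0}^n(1+j)^{-2}(1+n-j)^{-2}\lesssim n^{d-3}.
\]
So $\operatorname{Var}(n^{6-d}\mathcal N_n)\lesssim n^{9-d}$, which is summable for $d\ge11$. This gives convergence in $L^2$, and the Borel--Cantelli lemma gives almost sure convergence.\qed

\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman. On the number of incipient spanning clusters. \emph{Nuclear Phys. B} 485, 1997.

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M.~Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111, 1987.

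\bibitem{AN} M.~Aizenman and C.~M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

\bibitem{AS} A.~Asselah and B.~Schapira. On the number of pioneers in high-dimensional critical percolation. arXiv:2610.35553.

\bibitem{ASS} A.~Asselah, B.~Schapira and P.~Sousi. Capacity in high dimensional percolation. arXiv:2509.21253.

\bibitem{ALW} S.~Athreya, W.~L\"ohr and A.~Winter. The gap between Gromov-vague and Gromov--Hausdorff-vague topology. \emph{Stochastic Process. Appl.} 126, 2016.

\bibitem{BA} D.~J.~Barsky and M.~Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.

\bibitem{BRH} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

\bibitem{CCFK} M.~Cabezas, D.~A.~Croydon, A.~Fribergh and N.~Kawamoto. Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions. arXiv:2607.24561.

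\bibitem{CCHS25} S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe. Robust construction of the incipient infinite cluster in high dimensional critical percolation. arXiv:2502.10882.

\bibitem{CCHS26} S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe. Convergence of $k$-point functions in high dimensional percolation. arXiv:2604.08462.

\bibitem{CH} S.~Chatterjee and J.~Hanson. Restricted percolation critical exponents in high dimensions. \emph{Comm. Pure Appl. Math.} 73, 2020.

\bibitem{CHS} S.~Chatterjee, J.~Hanson and P.~Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Comm. Math. Phys.} 403, 2023.

\bibitem{DM} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185, 2023.

\bibitem{Dyn} E.~B.~Dynkin. A probabilistic approach to one class of nonlinear differential equations. \emph{Probab. Theory Related Fields} 89, 1991.

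\bibitem{FH} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.

\bibitem{Har} T.~Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.

\bibitem{HMS} T.~Hutchcroft, E.~Michta and G.~Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51, 2023.

\bibitem{KN} G.~Kozma and A.~Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem{LG} J.-F.~Le~Gall. \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, 1999.

\bibitem{PS} R.~Panis and B.~Schapira. Sharp bounds on the half-space two-point function for high-dimensional Bernoulli percolation. Preprint, 2026.

\bibitem{PS2} R.~Panis and B.~Schapira. On reversing the Simon--Lieb inequality in high-dimensional percolation. arXiv:2605.30299.

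\end{thebibliography}

\end{document}
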